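\documentclass[12pt]{article}
\usepackage[a4paper,total={6.3in,8.9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\K}{\mathcal K}
\newcommand{\Ent}{\mathsf H}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Ext}{Ext}

\title{Extractors with Seed Length $\log n+O(\log\log\log n)$\\ from Folded Algebraic-Geometric Parvaresh--Vardy Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

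\begin{document}
\maketitle

\begin{abstract}
A seeded extractor converts any $n$-bit source of min-entropy $k$ into nearly uniform bits, using a short random seed. Many applications try all seeds, so they depend on how close the seed length is to its optimum, $\log n+O(1)$.

For every $k\ge\log^4n$ and all constants $\alpha,\eps>0$, we construct explicit strong extractors with error $\eps$, output length $(1-\alpha)k$ and seed length $\log n+O(\log\log\log n)$. The number of seeds is thus $n\cdot\poly(\log\log n)$. For $k=\sqrt n$, say, earlier constructions with output length $\Omega(k)$ used $n^{1+\Omega(1)}$ seeds. The main step is a condenser that keeps almost all the entropy, has output entropy rate close to $1$, and has only $(n/k)\cdot\poly(\log\log n)$ seeds.

We start from the algebraic-geometric Parvaresh--Vardy rank condensers of Cohen, Doron and Goldgraber, which apply to affine sources. We extend their determinant argument to arbitrary sources, fold the code along an automorphism of a curve, and combine it with variety evasive sets.
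\end{abstract}

\tableofcontents

\section{Introduction}

Extractors and condensers purify weak sources of randomness. Their linear-algebraic counterparts, such as rank condensers and subspace designs, need to handle only sources that are uniform on a subspace. In that setting, Cohen, Doron and Goldgraber \cite{CDG26} recently obtained condensers with constant output entropy rate and seed length $\log n+O(1)$ over every fixed finite field. They did so by moving the construction of Guruswami, Umans and Vadhan \cite{GUV09} to algebraic curves. This paper concerns the corresponding problem for arbitrary sources, and for extraction in place of condensing.

\paragraph{Extractors.}
A \emph{$k$-source} is a distribution in which no outcome has probability above $2^{-k}$.

\begin{definition}[Strong extractor \cite{NZ96}]
A map $\Ext\colon\zo^n\times[D]\to\zo^m$ is a \emph{strong $(k,\eps)$-extractor} if, for every $k$-source $X$ and an independent uniform $Y\in[D]$, the pair $(Y,\Ext(X,Y))$ is $\eps$-close to uniform. We call $D$ the \emph{degree} and $\log D$ the \emph{seed length}.
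\end{definition}

Our degrees are always powers of two, and \emph{explicit} means computable in time $\poly(n)$. For constant $\eps$, a random map extracts almost all the entropy with seed length $\log n+O(1)$. For $k\le n/2$ this seed length is necessary \cite{RT00}.

Seed length $O(\log n)$ with output length $(1-\alpha)k$ was first achieved explicitly in \cite{LRVW03}. The extractor of \cite{GUV09} has seed length $\log n+O(\log k)$, which is $(1+o(1))\log n$ when $k=n^{o(1)}$. At the opposite end, when $k=\Omega(n)$, Ta-Shma, Zuckerman and Safra \cite{TZS06} obtained seed length $\log n+O(\log\log n)$, and Zuckerman \cite{Zuc07} obtained $\log n+O(1)$. For general $k$, Shaltiel and Umans \cite{SU05} reach $(1+\gamma)\log n$ but extract only $k/(\log n)^{O(1/\gamma)}$ bits. To our knowledge, no explicit extractor with seed length $(1+o(1))\log n$ and output length $\Omega(k)$ was known for $k=n^c$, for any constant $0<c<1$. Our main result closes this gap.

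\begin{theorem}[see Section~\ref{sec:final}]\label{thm:ext}
Let $\alpha,\eps\in(0,1)$ be constants. For all sufficiently large $n$ and all $\log^4n\le k\le n$, there is an explicit strong $(k,\eps)$-extractor with output length at least $(1-\alpha)k$ and seed length at most
\[
 \log n+6\log\log\log n+O(1).
\]
With seed length $\log n+\log\log n+O(1)$, the same holds for every $k$ above a constant.
\end{theorem}

We do not reach the exact optimum $\log n+O(1)$, and we treat only constant error.

\paragraph{Condensers.}
Write $\dist_\kappa(Z)$ for the statistical distance from $Z$ to the nearest $\kappa$-source on the same range.

\begin{definition}[Condenser]
A map $C\colon\zo^n\times[D]\to\zo^k$ is a \emph{$(k,\alpha)$-condenser} if every $k$-source $X$ satisfies $\E_{y\in[D]}\dist_{(1-\alpha)k}(C(X,y))\le\alpha$.
\end{definition}

For $\alpha<1/2$ such a map has degree $\Omega(n/k)$, because a $k$-source can be constant on the outputs of $\lfloor n/k\rfloor-1$ seeds. We come close to this bound.

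\begin{theorem}[see Sections~\ref{sec:linear} and~\ref{sec:final}]\label{thm:cond}
Let $\alpha\in(0,1)$ be a constant and let $n$ be sufficiently large.
\begin{enumerate}
\item For $\log^4n\le k\le n$, there is an explicit $(k,\alpha)$-condenser of degree $O\bigl(\frac nk(\log\log n)^6\bigr)$.
\item For every $k\le n$ above a constant, there is an explicit $(k,\alpha)$-condenser of degree $O\bigl(\frac nk\log n\bigr)$ that is $\F_2$-linear for each seed.
\end{enumerate}
\end{theorem}

For $k\ge\log n$, the second part extends the binary affine-source condensers of \cite{CDG26} to all sources. It also divides their degree by $\Omega(k/\log n)$.

\paragraph{Samplers.}
Theorem~\ref{thm:ext} yields averaging samplers on $\zo^m$ with failure probability $\delta$ that use about $(1+\alpha)m+\log(1/\delta)$ random bits. Their number of samples exceeds their number of random bits by only a poly-log-log factor. See Section~\ref{sec:samplers}.

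\subsection{Proof technique}

Extracting from a $k$-bit string of high entropy rate costs a factor $k$ in the degree \cite{Zuc07}. So it suffices to prove Theorem~\ref{thm:cond}.

\paragraph{The PV--Moore determinant.}
A Parvaresh--Vardy code \cite{PV05} regards its input as an element $z$ of a large extension of $\F_q$. It lifts $z,z^q,\dots,z^{q^{h-1}}$ to functions on a curve and evaluates them at a point chosen by the seed. For a linear source, the analysis in \cite{CDG26} takes the determinant of the lifts of a basis. At one place, which we call the \emph{decoding place}, this is a Moore determinant, so it is nonzero. Every lost dimension is one of its zeros. A second evaluation, following \cite{TU12}, brings the output down to $\F_q$.

\paragraph{From rank to entropy.}
We take $q^h$ elements of the source in place of a basis, and all monomials of individual degree below $q$ in place of linear forms. At the decoding place we get an ordinary Vandermonde determinant. At a seed where the inputs collide in large groups, the determinant vanishes to high order. Its degree shows that this is rare. This is a determinantal form of the method of multiplicities \cite{DKSS13}, which was applied to Parvaresh--Vardy codes in \cite{TU12}. Determinants of this kind appear in \cite{BP89}.

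\paragraph{Folding.}
So far the degree is about $n$, and we need $n/k$. Suppose that an automorphism of the curve acts at the decoding place as a power of Frobenius. Then the outputs at successive points of an orbit overlap, and one slightly longer output contains many of them. This is the folding of Guruswami and Rudra \cite{GR08}. It was carried to cyclotomic function fields in \cite{Gur10} and used for subspace designs in \cite{GXY18}. For inputs of length $N$ the lifts then have degree about $N\log N$. The extra logarithm is the one in Theorem~\ref{thm:cond}(2).

\paragraph{Sharing the logarithm.}
We use a twist of a cyclotomic subfield of the type studied in \cite{Gur10}. It has $L$ decoding places, and the automorphism acts in the same way at all of them. We store one string of length $N$ at each place, and the lifts have degree roughly $(L+\log N)N$. The output has high entropy as soon as one of the $L$ strings does, so the construction is a \emph{merger}. For $L\approx\log n$ the logarithm is absorbed. It remains to map the source to $\log n$ strings of length about $n/\log n$, one of which keeps its entropy.

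\paragraph{Short blocks.}
For this task we apply the folded code separately to blocks of polylogarithmic length, where it loses only a factor $\log\log n$. The analysis now fails if the source lies on a variety of low degree over the field of a block. Encoding the input into a variety evasive set, in the style of Dvir, Koll\'ar and Lovett \cite{DL12,DKL14}, excludes this. That argument needs the entropy to be within a polylogarithmic factor of the input length. We reduce to this case by the chain rule.

\section{Preliminaries}

Logarithms are in base $2$. We write $\Ent$ for Shannon entropy and $U_S$ for the uniform distribution on $S$.

\begin{lemma}\label{lem:dist}
Let $Z$ be a distribution on at least $2^\kappa$ points.
\begin{enumerate}
\item $\dist_\kappa(Z)$ is at most the mass of the outcomes of probability above $2^{-\kappa}$.
\item The outcomes of probability above $2^{1-\kappa}$ have mass at most $2\dist_\kappa(Z)$.
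\item $\Ent(Z)\ge(1-\dist_\kappa(Z))\kappa-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The distance equals $\eta=\sum_z\max(0,\Pr[Z=z]-2^{-\kappa})$, which gives the first two parts. Also, $Z$ is a mixture in which a component of weight $1-\eta$ has min-entropy at least $\kappa+\log(1-\eta)$. The third part follows by concavity of $\Ent$.
\end{proof}

\begin{lemma}[Peeling]\label{lem:peel}
Suppose that every subset of $\zo^n$ of size at least $\beta2^k$ contains a nonempty set $S$ with $\E_y\dist_\kappa(C(U_S,y))\le\beta$. Then $\E_y\dist_\kappa(C(X,y))\le2\beta$ for every $k$-source $X$.
\end{lemma}
\begin{proof}
Repeatedly subtract from $X$ the largest possible multiple of such a $U_S$, until fewer than $\beta2^k$ points remain in the support. The remaining mass is below $\beta$. Now use the convexity of $\dist_\kappa$.
\end{proof}

The multiplicity $\mult(R,z)$ is the least degree of a monomial of $R(z+Y)$. We use the following facts from \cite{DKSS13}.

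\begin{fact}\label{fact:mult}
Let $R\ne0$ be a polynomial over $\F_q$ of degree at most $\delta$.
\begin{enumerate}
\item For every point $z$ over an extension field, there is a Hasse derivative $R'$ of $R$ with $R'(z)\neq0$ such that $\mult(R,z')\le\mult(R,z)+\mult(R',z')$ for all $z'$.
\item If $g$ is a tuple of polynomials or power series, then $R\circ g$ vanishes at $a$ to order at least $\mult(R,g(a))$.
\item The average multiplicity of $R$ over all $\F_q$-points is at most $\delta/q$.
\end{enumerate}
\end{fact}

\begin{fact}[B\'ezout's inequality \cite{Hei83}]\label{fact:bezout}
If a family of polynomials of degree at most $\delta$ in $c$ variables has finitely many common zeros over an algebraically closed field, then it has at most $\delta^c$.
\end{fact}

The next lemma is a special case of the extractor in \cite{Zuc07}. Its short proof is recalled in Appendix~\ref{app}.

\begin{lemma}\label{lem:walk}
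For all $\alpha,\eps\in(0,1)$ there is $\eta>0$ such that, for all large $k$, there is an explicit strong $((1-\eta)k,\eps)$-extractor on $\zo^k$ of degree at most $k$ and output length at least $(1-\alpha)k$.
\end{lemma}

\subsection{Function fields}

We follow the notation of \cite{Sti09}. The first fact is a consequence of Weil's theorem.

\begin{fact}[{\cite[Theorem 5.1]{Wan97}}]\label{fact:primes}
Let $p\in\F_r[x]$ be irreducible of degree $\ell$. Every nonzero residue class modulo $p$ contains at least $(r^{b-\ell}-(\ell+2)r^{b/2})/b$ monic irreducible polynomials of degree $b$.
\end{fact}

\paragraph{The Garcia--Stichtenoth tower.}
Let $F_i=\F_{r^2}(x_1,\dots,x_i)$, where $x_{e+1}^r+x_{e+1}=x_e^r/(x_e^{r-1}+1)$. We need these properties \cite{GS96,SAK01}, which are collected in \cite[Section 2.1]{CDG26}. The field $F_i$ has degree $r^{i-1}$ over $\F_{r^2}(x_1)$ and genus $g\le r^i$. The function $x_1$ has a unique pole $P_\infty$, which is rational. There is an explicit set $\mathcal R_i$ of $r^i(r-1)$ other rational places. A basis of $\mathcal L(\mu P_\infty)$ can be computed in polynomial time, and it can be evaluated by substitution wherever $x_1^r+x_1$ is finite and nonzero. Finally, by \cite[Corollary 5.2.10]{Sti09}, $F_i$ has at least $(r^{2b}-(2+7g)r^b)/b$ places of degree $b$.

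\section{Folded Algebraic-Geometric Parvaresh--Vardy Mergers}

From now on, fix a constant $0<\beta\le1/20$, and let $q$ be a power of $4$ with $q^\beta\ge136/\beta$. Implicit constants may depend on $\beta$.

\subsection{Construction framework}

The parameters are a number of rows $L\ge1$, a row length $N\ge2$, and an integer $1\le h\le N$. Let $j$ be the least power of $3$ with $q^j\ge2j(L+1)$. Let $\ell\ge3$ be the least odd integer with $q^\ell\ge N$. Set
\[
 K_0=\F_{q^\ell},\qquad K=\F_{q^{2\ell}},\qquad Q=q^\ell+1,\qquad \K=\F_{q^{2jQ}}.
\]
Then $j=O(\log 2L)$, $q^j=\poly(L)$ and $N\le Q=O(N)$. An input is an element of $\K^L$.

\paragraph{The curve.}
Let $\gamma$ generate $K^\times$, and let $\theta$ generate $K_0$ over $\F_q$. As $\ell$ is odd, $\theta$ also generates $K$ over $\F_{q^2}$. Choose a basis of $K$ over $\F_{q^2}$, so that the elements of $K$ become commuting $\ell\times\ell$ matrices. Our curve is
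\begin{equation}\label{eq:curve}
 v^{(q^2)}=\gamma\,(x+\theta)\,v,
\end{equation}
where $v=(v_1,\dots,v_\ell)^T$ and the power on the left is taken entrywise. For $a$ in an algebraically closed extension of $\F_{q^2}$, let $S_a$ be the set of nonzero solutions $v$ with $x=a$.

\begin{lemma}\label{lem:curve}
Suppose that $a$ is not a conjugate of $\theta$.
\begin{enumerate}
\item At $x=a$, all solutions of \eqref{eq:curve} are simple, and $K^\times$ acts simply transitively on $S_a$. Every function on $S_a\cup\{0\}$ is given by a unique polynomial of individual degrees below $q^2$.
\item If $a$ has minimal polynomial $\pi$ of degree $e$ over $\F_{q^2}$, then $v^{(q^{2e})}=\gamma^e\pi(\theta)v$ for all $v\in S_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
The equations have pairwise coprime leading monomials $v_i^{q^2}$. So the monomials of individual degrees below $q^2$ form a basis of the quotient ring. The Jacobian $\gamma(a+\theta)$ is invertible, so this ring is reduced and there are exactly $|K|$ solutions. They form a $K$-vector space, which must be a line. For the second part, iterating \eqref{eq:curve} gives $v^{(q^{2e})}=\gamma^e\prod_{i<e}(a^{q^{2i}}+\theta)v$. In characteristic two the product is $\pi(\theta)$.
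\end{proof}

\paragraph{Decoding places.}
There are at least $q^j/(2j)\ge L+1$ monic irreducible polynomials of degree $j$ in $\F_q[x]$. Choose $L$ of them, $\pi_1,\dots,\pi_L$, that do not vanish at $\theta$, and fix a root $a_u$ of each $\pi_u$. They stay irreducible over $\F_{q^2}$ because $j$ is odd. What matters is that every $\pi_u(\theta)$ lies in $K_0^\times$.

\begin{lemma}[Lifted Frobenius maps]\label{lem:lift}
There are $\F_q$-linear maps $\tau_i\colon\K^L\to\F_{q^2}[x,v]$, for $i\ge0$, with the following properties.
\begin{enumerate}
\item $\tau_i(z)$ has degree below $jL$ in $x$ and total degree at most $\ell(q^2-1)$ in $v$. It is invariant under $v\mapsto\lambda v$ for $\lambda\in K_0^\times$.
\item $\tau_{i+2j}(z)(x,v)=\tau_i(z)(x,\gamma^jv)$.
\item For each $u\in[L]$ and $v\in S_{a_u}$, there is an $\F_q$-automorphism $\iota$ of $\K$ such that $\tau_i(z)(a_u,v)=\iota(z_u^{q^i})$ for all $i$ and $z$.
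\end{enumerate}
\end{lemma}
\begin{proof}
The group $K^\times/K_0^\times$ is cyclic of order $Q\equiv2\pmod 3$, so $\gamma^j$ generates it. Fix $v_u\in S_{a_u}$. Each $v\in S_{a_u}$ has the form $\lambda\gamma^{je}v_u$ with $\lambda\in K_0^\times$ and a unique $e=e(v)\in\Z/Q$. For $z\in\K^L$ define
\[
 \phi_u(v)=z_u^{q^{2je(v)}},\qquad \phi_u(0)=0 .
\]
Let $\Phi$ be the $q^{2j}$-th power map. By Lemma~\ref{lem:curve}(2), $\Phi$ acts on $S_{a_u}$ as $\gamma^j\pi_u(\theta)$, so it increases $e(v)$ by one. Hence $\phi_u$ commutes with $\Phi$. The unique interpolating polynomial of $\phi_u$ therefore has coefficients in $\F_{q^{2j}}=\F_{q^2}(a_u)$.

Apply the Chinese remainder theorem modulo $\pi_1\cdots\pi_L$ to these coefficients. This gives a polynomial in $\F_{q^2}[x,v]$ that obeys the degree bounds and equals $\phi_u$ on $\{a_u\}\times S_{a_u}$ for every $u$. Let $g_z$ be its average over the group $K_0^\times$, which has odd order. Averaging preserves the degree bounds and these values. For $i=i_0+2ji_1$ with $0\le i_0<2j$, set
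\[
 \tau_i(z)(x,v)=g_{z'}(x,\gamma^{ji_1}v),\qquad z'=(z_1^{q^{i_0}},\dots,z_L^{q^{i_0}}).
\]
The first two properties are immediate. The third holds with $\iota=\Phi^{e(v)}$.
\end{proof}

\paragraph{Evaluation places.}
Let $b=4(\ell+j)$ and $K'=\F_{q^{2b}}$. Let $\Pi$ be a set of $\lceil q(jL+\ell)/b\rceil$ monic irreducible polynomials $\pi\in\F_{q^2}[x]$ of degree $b$ with $\pi(\theta)=\gamma^{-b}$. Such a set exists: Fact~\ref{fact:primes} supplies at least $q^b(q^{b/2}-b)/b\ge q^b$ polynomials, and we need at most $q(q^j+\ell)$. For each $\pi\in\Pi$, fix a root $a_\pi\in K'$ and a vector $v_\pi\in S_{a_\pi}$. By Lemma~\ref{lem:curve}(2), all vectors in $S_{a_\pi}$ have entries in $K'$.

\paragraph{Reducing the alphabet.}
To pass from $K'$ to $\F_q$, we use the double evaluation of \cite{CDG26} and keep track of multiplicities. Functionals act on tuples entrywise.

\begin{lemma}\label{lem:inner}
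There is a family $\Psi$ of $O(b)$ $\F_q$-linear maps $K'\to\F_q$, computable in time $\poly(|K'|)$, such that for every polynomial $R\ne0$ over $\F_q$ of degree at most $\delta$ and every point $z$ over $K'$,
\[
 \E_{\psi\in\Psi}\mult(R,\psi(z))\le\mult(R,z)+2\delta/q.
\]
\end{lemma}
\begin{proof}
Put $r=q^2$ and $b'=b/2$, so that $K'$ has degree $b'$ over $\F_{r^2}$. Take the least $i\ge1$ with $r^i\ge b'$. The field $F_i$ has a place $P_0$ of degree $b'$, which we find in Appendix~\ref{app}. Identify its residue field with $K'$, and let $\mu=b'+2g-1\le3r^i$. By Riemann--Roch, the residue map $\mathcal L(\mu P_\infty)\to K'$ is onto. Fix a linear right inverse $J$.

Choose a basis $1,\omega_1,\omega_2,\omega_3$ of $\F_{r^2}$ over $\F_q$. To $c=c_0+\sum c_e\omega_e$ attach the polynomial $l_c(T)=c_0+\sum c_eT_e$. The family consists of the maps
\[
 z\mapsto l_{J(z)(P)}(t),\qquad P\in\mathcal R_i,\quad t\in\F_q^3 .
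\]
Its size is $r^i(r-1)q^3\le q^7b'$.

Let $R'$ be the derivative given by Fact~\ref{fact:mult}(1) at $z$. The function $R'(J(z))$ lies in $\mathcal L(\delta\mu P_\infty)$ and is nonzero at $P_0$. It thus has at most $\delta\mu$ zeros with multiplicity. By Fact~\ref{fact:mult}(2),
\[
 \E_P\mult(R,J(z)(P))\le\mult(R,z)+\frac{\delta\mu}{r^i(r-1)}\le\mult(R,z)+\frac\delta q .
\]
Next fix $c=J(z)(P)$, and let $R''$ be the derivative given by Fact~\ref{fact:mult}(1) at $c$. The polynomial $R''(l_c(T))$ has degree at most $\delta$ and is nonzero at $T=\omega$. So Fact~\ref{fact:mult} gives $\E_t\mult(R,l_c(t))\le\mult(R,c)+\delta/q$. Combining the two bounds proves the lemma.
\end{proof}

\begin{definition}[Folded AGPV merger]\label{def:merger}
Let $w=1+\lfloor\beta h/(2j)\rfloor$. A seed is a triple $y=(\pi,t,\psi)$ with $\pi\in\Pi$, $\psi\in\Psi$ and $t\in\{0,w,2w,\dots,(\lceil Q/w\rceil-1)w\}$. For $z\in\K^L$ set
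\[
 E_y(z)=\Bigl(\psi\bigl(\tau_i(z)(a_\pi,\gamma^{jt}v_\pi)\bigr)\Bigr)_{0\le i<h+2j(w-1)} .
\]
We list some seeds twice, so that the number $D$ of seeds is a power of two.
\end{definition}

Each $E_y$ is $\F_q$-linear and outputs between $h$ and $(1+\beta)h$ symbols. Since $|\Pi||\Psi|=O(jL+\ell)$ and $\beta h/(2j)\le w\le Q$,
\begin{equation}\label{eq:degree}
 D=O\bigl(\log^2(2L)\cdot(L+\log N)\cdot N/h\bigr).
\end{equation}

The construction takes time $\poly(N,L)$. The fields $K$ and $K'$ have polynomial size and can be searched exhaustively. The points $a_u,v_u$ and the field $\K$ all lie in the extension of $\F_q$ of degree $2j(|K|-1)$, which is constructible by \cite{Sho90}. Equation \eqref{eq:curve} is $\F_{q^2}$-linear in $v$, so solving it and interpolating are linear algebra.

\subsection{The condensing property}

For $\pi\in\Pi$, $e\in\Z/Q$ and $\psi\in\Psi$, define the \emph{window}
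\[
 W_{\pi,e,\psi}(z)=\Bigl(\psi\bigl(\tau_i(z)(a_\pi,\gamma^{je}v_\pi)\bigr)\Bigr)_{0\le i<h}.
\]
By Lemma~\ref{lem:lift}(2), $E_{\pi,t,\psi}(z)$ contains the $w$ windows with $e=t,\dots,t+w-1$.

\begin{proposition}\label{prop:avg}
Let $z^{(1)},\dots,z^{(r)}\in\K^L$, and let $R$ be a polynomial over $\F_q$ of degree at most $\delta$ in $rh$ variables. Suppose that, for some $u\in[L]$, $R$ is nonzero at the point $\bigl((z^{(s)}_u)^{q^i}\bigr)_{s\in[r],\,0\le i<h}$. Then, for uniformly random $\pi,e,\psi$,
\[
 \E\,\mult\Bigl(R,\bigl(W_{\pi,e,\psi}(z^{(s)})\bigr)_{s\in[r]}\Bigr)\le3\delta/q .
\]
\end{proposition}
\begin{proof}
Write $\tau(x,v)=(\tau_i(z^{(s)})(x,v))_{s,i}$. Regard $x$ as an element of an algebraic closure of $\F_{q^2}(x)$, and put
\[
 \Delta(x)=\prod_{v\in S_x}R(\tau(x,v)).
\]
The entries of each $v\in S_x$ are separable over $\F_{q^2}(x)$ and integral over $\F_{q^2}[x]$. The Galois group permutes $S_x$. Hence $\Delta\in\F_{q^2}[x]$.

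To bound its degree, extend the absolute value $|f|=2^{\deg f}$ to the algebraic closure, and let $\|v\|=\max_i|v_i|$. Equation \eqref{eq:curve} gives $\|v\|^{q^2}\le|x|\,\|v\|$, that is, $\|v\|^{q^2-1}\le|x|$. By Lemma~\ref{lem:lift}(1), the entries of $\tau(x,v)$ have absolute value at most $|x|^{jL+\ell}$. Therefore
\[
 \deg\Delta\le(|K|-1)\,\delta\,(jL+\ell).
\]

Let $a\in\overline{\F}_q$ be any element that is not a conjugate of $\theta$. By Hensel's lemma, each vector of $S_a$ lifts uniquely to a solution of \eqref{eq:curve} in power series in $x-a$. By counting, these lifts are all the nonzero solutions. Thus $\Delta(a)=\prod_{v\in S_a}R(\tau(a,v))$, and $\Delta$ vanishes at $a$ to order at least $\sum_{v\in S_a}\mult(R,\tau(a,v))$.

At $a=a_u$ every factor is nonzero, by Lemma~\ref{lem:lift}(3) and the hypothesis. So $\Delta\ne0$. Each $a_\pi$ has $b$ conjugates over $\F_{q^2}$, and $\Delta$ vanishes to the same order at all of them. Comparing with the degree, we get
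\[
 \E_{\pi\in\Pi}\ \E_{v\in S_{a_\pi}}\mult(R,\tau(a_\pi,v))\le\frac{\delta(jL+\ell)}{b|\Pi|}\le\frac\delta q .
\]
By $K_0^\times$-invariance, the inner average equals the average over $v=\gamma^{je}v_\pi$ with $e\in\Z/Q$. Lemma~\ref{lem:inner} completes the proof.
\end{proof}

We apply this to the following polynomial, which plays the role of the PV--Moore determinant. For $M\ge1$, take $q^M$ tuples $Y_1,\dots,Y_{q^M}$ of $M$ variables each, and let
\[
 V_M=\det\bigl(Y_s^{\,\nu}\bigr)_{s\in[q^M],\ \nu\in\{0,\dots,q-1\}^M}.
\]
It has degree at most $q^M\cdot qM$.

\begin{lemma}[Collisions force multiplicity]\label{lem:collide}
Let $\zeta_1,\dots,\zeta_{q^M}\in\F_q^M$, let $\mu\ge1$ be an integer, and put $\Gamma=\binom{M+\mu-1}{M}$. Partition the indices $s$ into classes according to the value of $\zeta_s$. If $n'$ indices lie in classes of size at least $2\Gamma$, then $\mult(V_M,\zeta)\ge\mu n'/2$.
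\end{lemma}
\begin{proof}
Substitute $Y_s=\zeta_s+T_s$. Row $s$ becomes $\sum_\nu T_s^\nu\,r_\nu(\zeta_s)$, where the vector $r_\nu(\zeta_s)$ depends only on $\nu$ and $\zeta_s$. By multilinearity, the determinant is the sum over all tuples $(\nu_s)_s$ of
\[
 \prod_sT_s^{\nu_s}\cdot\det\bigl(r_{\nu_s}(\zeta_s)\bigr)_s .
\]
A term is zero unless the exponents $\nu_s$ are distinct within each class. Only $\Gamma$ exponents have total degree below $\mu$. So in a nonzero term, at least half of the indices of each large class contribute degree at least $\mu$.
\end{proof}

We will need the merger on several inputs at once. For $z=(z_1,\dots,z_c)\in(\K^L)^c$, let $E^c_y(z)=(E_y(z_1),\dots,E_y(z_c))$. For nonempty $I\subseteq[c]$, call a set $S\subseteq(\K^L)^c$ \emph{$I$-unisolvent} if $|S|=q^{h|I|}$ and the following holds for some $u\in[L]$: no nonzero polynomial over $\K$ of individual degrees below $q^h$ vanishes at all the points $(z_{i,u})_{i\in I}$, $z\in S$.

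\begin{theorem}\label{thm:merger}
If $S$ is $I$-unisolvent and $\kappa=(1-\beta)h|I|\log q$, then $\E_y\dist_\kappa(E_y^c(U_S))\le\beta$.
\end{theorem}
\begin{proof}
Let $M=h|I|$, and index the tuples of variables of $V_M$ by $S$. For $z\in S$, substitute $Y_z=(z_{i,u}^{q^{i'}})_{i\in I,\,0\le i'<h}$. The columns of the matrix become all monomials in $(z_{i,u})_{i\in I}$ of individual degrees below $q^h$. So the determinant is nonzero. By Proposition~\ref{prop:avg}, the average multiplicity of $V_M$ at the point given by $\zeta_z=(W_{\pi,e,\psi}(z_i))_{i\in I}$ is at most $3M|S|$.

Take $\mu=\lceil24M/\beta\rceil$ in Lemma~\ref{lem:collide}. Then
\[
 2\Gamma\le2(68/\beta)^M\le q^{\beta M}.
\]
Let $f(\pi,e,\psi)$ be the fraction of $z\in S$ whose class has size at least $q^{\beta M}$. The lemma gives $\E f\le6M/\mu\le\beta/4$.

Now consider a seed $y=(\pi,t,\psi)$. For each $0\le e<w$, the fibres of $E^c_y$ on $S$ refine the classes for $(\pi,t+e,\psi)$. So the fraction of $z$ in fibres of size at least $q^{\beta M}$ is at most $\E_{e<w}f(\pi,t+e,\psi)$. For uniform $t$ and $e$, each residue of $t+e$ modulo $Q$ has probability at most $2/Q$. Listing seeds twice costs another factor of at most two. Hence this fraction is at most $\beta$ on average over $y$. All other outputs have probability below $q^{\beta M}/|S|=2^{-\kappa}$, and Lemma~\ref{lem:dist}(1) applies.
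\end{proof}

\subsection{A first instantiation: linear condensers}\label{sec:linear}

Embed $\zo^N$ into $\K$ by an $\F_2$-linear injection.

\begin{corollary}[Merging]\label{cor:merge}
Let $\rho_1,\dots,\rho_L\colon\zo^n\to\zo^N$. Suppose that every set $A$ of size at least $\beta2^k$ has $|\rho_u(A)|\ge q^h$ for some $u$. Then $C(x,y)=E_y(\rho_1(x),\dots,\rho_L(x))$ satisfies
\[
 \E_y\dist_{(1-\beta)h\log q}(C(X,y))\le2\beta
\]
for every $k$-source $X$. Its output has at most $(1+\beta)h\log q$ bits, and its degree is given by \eqref{eq:degree}.
\end{corollary}
\begin{proof}
Each such $A$ contains $q^h$ elements on which some $\rho_u$ is injective. Their images form a unisolvent set with $c=1$, since a nonzero univariate polynomial of degree below $q^h$ has fewer than $q^h$ roots. Apply Theorem~\ref{thm:merger} and Lemma~\ref{lem:peel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}(2)]
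Take $L=1$, $N=n$, the identity map $\rho_1$, and $h=\lfloor(1-\beta)k/\log q\rfloor$. For large $k$, after padding the output, we get a linear $(k,3\beta)$-condenser of degree $O((n/k)\log n)$. Choose $\beta\le\alpha/3$.
\end{proof}

\section{An Improved, Nonlinear Construction}

The factor $\log n$ above comes from the term $\log N$ in \eqref{eq:degree}. That term is small when $N$ is small, and it is harmless when $L\ge\log N$. This section uses both observations.

\subsection{Condensing by a small factor}

The following lemma adapts the construction of \cite{DL12,DKL14}, which uses pairwise coprime exponents. Let $c\ge2$ and $1\le c_1\le c$. Let $\xi_1,\dots,\xi_c\in\K$ be distinct. Let $p_1,\dots,p_c\in[B,2B]$ be distinct primes that do not divide $|\K|-1$, so that $p_i$-th roots in $\K$ exist and are unique. For $f\in\K[T]$ of degree below $c_1$, put
\[
 \mathrm{Enc}(f)=\bigl(f(\xi_1)^{1/p_1},\dots,f(\xi_c)^{1/p_c}\bigr)\in\K^c .
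\]
This map is injective.

\begin{lemma}\label{lem:evasive}
Let $A$ be a set of more than $(cB)^c$ points in the image of $\mathrm{Enc}$. Then there is $I\subseteq[c]$ of size $c-c_1+1$ such that no nonzero polynomial in $\K[Z_i:i\in I]$ of individual degrees below $B$ vanishes on $A$.
\end{lemma}
\begin{proof}
Suppose that every such $I$ has a polynomial $R_I$ that does vanish on $A$. Consider the system consisting of all the $R_I$, together with the Reed--Solomon parity checks applied to $(Z_i^{p_i})_{i\in[c]}$. Its equations have degree at most $cB$ and hold on $A$. By Fact~\ref{fact:bezout}, its zero set over $\overline\K$ is infinite, so it contains an irreducible curve.

Take a place $P$ of the function field of this curve at which some coordinate has a pole. Write $\min_iv_P(Z_i^{p_i})=-\mu<0$. Multiply the vector $(Z_i^{p_i})_i$ by a function of valuation $\mu$ and reduce at $P$. The result is a nonzero Reed--Solomon codeword over $\overline\K$, so its weight is at least $c-c_1+1$. Hence there is a set $I$ of that size with $v_P(Z_i)=-\mu/p_i$ for all $i\in I$.

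A monomial $\prod_{i\in I}Z_i^{e_i}$ has valuation $-\mu\sum_ie_i/p_i$. These numbers are distinct for $0\le e_i<B$, because the $p_i\ge B$ are distinct primes. So $R_I$ does not vanish on the curve, a contradiction.
\end{proof}

\begin{proposition}\label{prop:small}
For all large $s$ and all $\log^2s\le k\le s$, there is an explicit $(k,5\beta)$-condenser on $\zo^s$ of degree $O\bigl(\frac sk\log(\frac sk\log s)\bigr)$.
\end{proposition}
\begin{proof}
Set
\[
 h=\Bigl\lceil\frac{\log s}{\beta\log q}\Bigr\rceil,\qquad B=q^h,\qquad c=\Bigl\lfloor\frac{k}{(1+2\beta)\log B}\Bigr\rfloor,\qquad c_1=\lceil\beta c\rceil .
\]
Then $s^{1/\beta}\le B\le qs^{1/\beta}$ and $c=\Theta(k/\log s)$. Use Definition~\ref{def:merger} with this $h$, with $L=1$, and with $N=\max(h,\lceil s/c_1\rceil)=O((s/k)\log s)$. The degree bound follows from \eqref{eq:degree}.

We have $|\K|\ge B\ge c$. The number $|\K|-1$ has $O(s)$ prime divisors, while $[B,2B]$ contains $\Omega(B/\log B)$ primes. So the $\xi_i$ and $p_i$ exist and can be found in time $\poly(s)$. Since $c_1N\ge s$, we may embed the input as a polynomial $f$ of degree below $c_1$. The condenser outputs $E_y^c(\mathrm{Enc}(f))$, which has at most $(1+\beta)c\log B\le k$ bits.

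As $c\le s\le B^\beta$, for large $s$ we have
\[
 (cB)^c\le B^{(1+\beta)c}\le2^{k(1+\beta)/(1+2\beta)}<\beta2^k .
\]
So Lemma~\ref{lem:evasive} applies to the encoding of any set of at least $\beta2^k$ inputs. It gives a set $I$, with $|I|\ge(1-\beta)c$, for which the matrix of values of the $B^{|I|}$ monomials has full column rank. The rows of a nonsingular square submatrix form an $I$-unisolvent set. Theorem~\ref{thm:merger} and Lemma~\ref{lem:peel} now give error at most $2\beta$, for output min-entropy
\[
 (1-\beta)|I|\log B\ge(1-4\beta)k-\log B\ge(1-5\beta)k. \qedhere
\]
\end{proof}

\subsection{Somewhere condensers for low entropy}

Write $\Lambda=\log\log n$, and let $L$ be the power of two with $\log n\le L<2\log n$. We now build the rows that will be fed to the merger.

\begin{proposition}\label{prop:rows}
For large $n$ and $\log^4n\le k\le n/L$, there are explicit maps $\rho_1,\dots,\rho_L\colon\zo^n\to\zo^N$, with $N=O(\Lambda^4n/L)$, such that every set $A$ of size at least $\beta2^k$ has $|\rho_u(A)|\ge2^{(1-15\beta)k}$ for some $u$.
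\end{proposition}
\begin{proof}
Put $s=Lk\le n$. We first encode the input in blocks of $s$ bits, in such a way that any large set has noticeable entropy in some block. We then compress every block.

\emph{Step 1: the blocks.}
Let $h_0=\lfloor\beta k/(2L\log q)\rfloor=\Theta(k/\log n)$. Cut the input into $L$ pieces of at most $\lceil n/L\rceil$ bits. A set of size at least $\beta2^{\beta k}>q^{h_0L}$ takes more than $q^{h_0}$ values on some piece. So Corollary~\ref{cor:merge} applies to these pieces, with $h_0$ and $\beta k$ in place of $h$ and $k$.

By \eqref{eq:degree}, the outputs for all seeds have total length $O(\Lambda^2n)$, and each has at most $k$ bits. Pack them, without splitting any, into blocks $W_1(x),\dots,W_r(x)\in\zo^s$, where $r=O(\Lambda^2n/s)$. Let
\[
 t=(1-\beta)h_0\log q-1=\Theta(k/\log n).
\]
If $|A|\ge2^{\beta k}$, then on $U_A$ some seed has error at most $2\beta\le1/4$. The fibres of the block containing its output refine the fibres of that output. So Lemma~\ref{lem:dist}(2) shows:
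\begin{quote}
$(*)$ If $|A|\ge2^{\beta k}$, there is a block $W_i$ such that at least half of the elements of $A$ lie in fibres of $W_i|_A$ of size at most $2^{-t}|A|$.
\end{quote}

\emph{Step 2: compressing one block.}
For each $e\ge0$ with $(1-\beta)^ek\ge t/4$, let $k_e=\lfloor(1-\beta)^ek\rfloor$. There are $O(\Lambda)$ such values. Each satisfies $k_e=\Omega(\log^3n)$ and $L\le s/k_e=O(\log^2n)$. Proposition~\ref{prop:small} gives a $(k_e,5\beta)$-condenser $C_e$ on $\zo^s$ of degree $D_e=O(\Lambda s/k_e)$. By repeating all seeds equally often, we may assume that $L$ divides $D_e$.

For $u\in[L]$, let $G_u$ be the concatenation of the maps $C_e(\cdot,y)$ over all $e$ and all $y\equiv u\pmod L$. Its output length is $\sum_eD_ek_e/L=O(\Lambda^2s/L)$.

Let $T\subseteq\zo^s$ with $t/2\le\log|T|\le k$. Some $e$ satisfies $(1-\beta)\log|T|-1\le k_e\le\log|T|$. Since $G_u$ determines each of its components, Lemma~\ref{lem:dist}(3) gives
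\begin{equation}\label{eq:block}
 \E_u\Ent(G_u(U_T))\ge\E_y\Ent(C_e(U_T,y))\ge(1-5\beta)^2k_e-1\ge(1-12\beta)\log|T| .
\end{equation}

\emph{Step 3: the chain rule.}
Define $\rho_u(x)=(G_u(W_1(x)),\dots,G_u(W_r(x)))$. Its length is $O(\Lambda^4n/L)$. We claim that every nonempty $A$ with $|A|\le2^k$ supports a distribution $X$ such that
\begin{equation}\label{eq:chain}
 \E_u\Ent(\rho_u(X))\ge(1-13\beta)(\log|A|-\beta k).
\end{equation}
We use induction on $|A|$. If $|A|<2^{\beta k}$, the right side is negative. Otherwise take $W_i$ from $(*)$, and group its fibres of size at most $2^{-t}|A|$ by the integer part $a\in\{0,\dots,k\}$ of the logarithm of their size. Some group covers at least $|A|/(2k+2)$ elements. Let $T$ be the set of values of $W_i$ on that group. Then
\[
 \log|T|+a\ge\log|A|-\log(4k+4),\qquad a\le\log|A|-t .
\]
Since $t=\Omega(\log^3n)$, this implies $\log|T|\ge t/2$, and also $\beta\log|T|\ge\log(4k+4)$.

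To sample $X$, choose a uniform value in $T$, and then sample from the distribution that the induction hypothesis provides on its fibre. The string $G_u(W_i(X))$ is part of $\rho_u(X)$ and is a function of $W_i(X)$. Hence
\[
 \Ent(\rho_u(X))\ge\Ent(G_u(U_T))+\Ent(\rho_u(X)\mid W_i(X)).
\]
By \eqref{eq:block} and induction, the average of the right side over $u$ is at least
\[
 (1-12\beta)\log|T|+(1-13\beta)(a-\beta k)
 =(1-13\beta)(\log|T|+a-\beta k)+\beta\log|T| .
\]
This is at least $(1-13\beta)(\log|A|-\beta k)$, which proves \eqref{eq:chain}.

Finally, given a set of size at least $\beta2^k$, apply \eqref{eq:chain} to a subset $A$ of size $\lceil\beta2^k\rceil$. For some $u$ we get $\log|\rho_u(A)|\ge\Ent(\rho_u(X))\ge(1-15\beta)k$.
\end{proof}

\subsection{Condensers and extractors}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:cond}(1)]
Choose $\beta\le\alpha/17$. If $k>n/L$, then Proposition~\ref{prop:small} with $s=n$ gives degree $O(\Lambda n/k)$. Otherwise, apply Corollary~\ref{cor:merge} to the maps of Proposition~\ref{prop:rows}, with $h=\lfloor(1-15\beta)k/\log q\rfloor$. The output has at most $k$ bits. On average it is $2\beta$-close to min-entropy $(1-\beta)h\log q\ge(1-17\beta)k$. As $\log N=O(L)$, the degree \eqref{eq:degree} is $O(\Lambda^2LN/k)=O(\Lambda^6n/k)$.
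\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $\Ext_0$ and $\eta$ come from Lemma~\ref{lem:walk} with parameters $\alpha$ and $\eps/2$. Let $C$ be a $(k,\min(\eta,\eps/2))$-condenser from Theorem~\ref{thm:cond}, and set
\[
 \Ext(x,(y,y'))=\Ext_0(C(x,y),y').
\]
For fixed $y$, the pair $(Y',\Ext_0(C(X,y),Y'))$ is within $\eps/2+\dist_{(1-\eta)k}(C(X,y))$ of uniform. Averaging over $y$ shows that $\Ext$ is a strong $(k,\eps)$-extractor. Its degree is at most $k$ times that of $C$. The two parts of Theorem~\ref{thm:cond} give degrees $O(n\Lambda^6)$ and $O(n\log n)$, respectively.
\end{proof}

\subsection{Averaging samplers}\label{sec:samplers}

An \emph{$(\eps,\delta)$-averaging sampler} maps a random string to a list of points in $\zo^m$. For every $f\colon\zo^m\to[0,1]$, the average of $f$ on the list must be within $\eps$ of $\E f$ with probability at least $1-\delta$. The next corollary uses the connection with extractors from \cite{Zuc97}.

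\begin{corollary}
Let $\alpha,\eps\in(0,1)$ be constants, and put $n=\lceil(1+\alpha)m\rceil+\lceil\log(1/\delta)\rceil+1$. If $n$ is large and $m\ge\log^4n$, there is an explicit $(\eps,\delta)$-averaging sampler on $\zo^m$ that uses $n$ random bits and $O(n(\log\log n)^6)$ samples.
\end{corollary}
\begin{proof}
Let $k=\lceil(1+\alpha)m\rceil$. Theorem~\ref{thm:ext}, with a suitably smaller constant in place of $\alpha$, gives a $(k,\eps)$-extractor with $m$ output bits. On random string $x$, list $\Ext(x,y)$ for all $y$. Fewer than $2^k$ strings overestimate $\E f$ by more than $\eps$, since the uniform distribution on them would otherwise violate the extractor property. The same holds for underestimates. The failure probability is thus at most $2^{k+1-n}\le\delta$.
\end{proof}

\paragraph{Comparison with previous results.}
Table~\ref{tab} lists explicit extractors for constant error. The constructions of \cite{DKSS13,TU12} extract more than ours, but spend a constant multiple of $\log n$ on the seed. Zuckerman's extractor remains better when $k=\Omega(n)$. For entropy rates close to one, Xun and Zuckerman \cite{XZ25} also obtain a nearly optimal dependence on the error.

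\begin{table}[ht]
\centering\small
\caption{Explicit extractors with constant error. Here $\alpha,\gamma>0$ are arbitrary constants.}\label{tab}
\smallskip
\begin{tabular}{@{}llll@{}}
\toprule
Reference & Min-entropy & Seed length & Output length\\
\midrule
\cite{LRVW03} & any & $O(\log n)$ & $(1-\alpha)k$\\
\cite{SU05} & any & $(1+\gamma)\log n$ & $k/(\log n)^{O(1/\gamma)}$\\
\cite{TZS06} & $\Omega(n)$ & $\log n+O(\log\log n)$ & $\Omega(k)$\\
\cite{Zuc07} & $\Omega(n)$ & $\log n+O(1)$ & $(1-\alpha)k$\\
\cite{GUV09} & any & $\log n+O(\log k)$ & $(1-\alpha)k$\\
\cite{DKSS13,TU12} & any & $O(\log n)$ & $k-k/\poly(\log n)$\\
\midrule
Theorem~\ref{thm:ext} & above a constant & $\log n+\log\log n+O(1)$ & $(1-\alpha)k$\\
Theorem~\ref{thm:ext} & at least $\log^4n$ & $\log n+O(\log\log\log n)$ & $(1-\alpha)k$\\
\bottomrule
\end{tabular}
\end{table}

\appendix
\section{Missing Proofs}\label{app}

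\begin{proof}[Proof of Lemma~\ref{lem:walk}]
For some absolute constant $c$ and every $m$, there is a strongly explicit $2^c$-regular graph on $\zo^m$ whose nontrivial normalized eigenvalues have absolute value at most $1/2$. Let $D$ be the largest power of two with $cD\le\alpha k$, and put $m=k-c(D-1)$. A $k$-bit string $x$ describes a walk $v_1,\dots,v_D$ in this graph. Define $\Ext_0(x,y)=v_y$.

Fix tests $T_1,\dots,T_D\subseteq\zo^m$. Call $x$ bad if the fraction of $y$ with $v_y\in T_y$ differs from the average density of the tests by at least $\eps/2$. By the expander Chernoff bound \cite{Hea08}, a uniform $x$ is bad with probability at most $2\exp(-\eps^2D/32)$.

Take $\eta=\eps^2\alpha/(128c)$. Since $D>\alpha k/(2c)$, a sample from a $(1-\eta)k$-source is bad with probability at most $2^{\eta k}\cdot2\exp(-2\eta k)$. For large $k$ this is below $\eps/2$. So no test on $(Y,\Ext_0(X,Y))$ has advantage above $\eps$.
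\end{proof}

\begin{proof}[Finding the place $P_0$ in Lemma~\ref{lem:inner}]
We have $r\ge16$, $b'\ge8$ and $g\le r^i\le rb'$. So the places of $F_i$ of degree $b'$ have total degree at least $r^{2b'}-(2+7rb')r^{b'}>r^i$. The zeros of $x_1^r+x_1$ have total degree at most $r\cdot r^{i-1}=r^i$, and its only pole is rational. Hence $x_1^r+x_1$ is finite and nonzero at some place of degree $b'$.

At such a place, the identity $x_{e+1}^r+x_{e+1}=x_e^{r+1}/(x_e^r+x_e)$ shows inductively that every $x_e^r+x_e$ is finite and nonzero. The equations of the tower are therefore unramified there. So the place is given by a tuple $(x_1,\dots,x_i)$ that satisfies these equations and generates $K'$ over $\F_{r^2}$. Conversely, every such tuple with $x_1^r+x_1\ne0$ gives a place of degree $b'$. There are at most $|K'|r^{i-1}\le|K'|b'$ solutions over $K'$ with $x_1^r+x_1\neq 0$. We list them one coordinate at a time and pick one that generates $K'$.
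\end{proof}

\end{document}
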